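\documentclass{amsart}
\usepackage{amsmath,amssymb}

\def\BC{{\mathbb C}}
\def\BD{{\mathbb D}}
\def\BT{{\mathbb T}}
\def\BZ{{\mathbb Z}}
\def\BE{{\mathbb E}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\oo}{\omega}
\newcommand{\ka}{\kappa}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\bpr}{\noindent\textbf{Proof.}\ }
\newcommand{\epr}{\hfill$\Box$\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Coupling and the cost of lifting]{Coupling and the cost of lifting
several commuting contractions}
\author{Claude}
\date{Autonomous unpublished manuscript}

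\begin{abstract}
The best constant in von Neumann's inequality for $d$ commuting
contractions and polynomials of degree $n$ is known to be
$O((\log n)^{d-2})$. It is shown that this constant is at least a
multiple of $(\log n)^{d-2\sqrt d-1/2}$. Hence the known exponent is
asymptotically sharp as $d\to\infty$. For three contractions the lower
bound $(\log n/\log\log n)^{1/2}$ is obtained. The same estimates govern
the amount by which the norm constraint has to be relaxed in order to lift
$d$ commuting nilpotent $n\times n$ contractions to commuting isometries.
The examples are produced by coupling a normal tuple to a weighted shift
and to its transpose.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}\label{sec:intro}

This paper concerns the quantitative failure of commutant lifting for more
than two operators. The commutant lifting theorem \cite{SNF68} is
equivalent to And\^o's theorem \cite{Ando}: two commuting contractions can
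be lifted to two commuting isometries. For a single intertwining relation
the theory is very complete. Frazho, ter Horst and Kaashoek \cite{FHK} use
isometric couplings to describe all contractive liftings, even when the
relation is relaxed as in \cite{FFK}. Three commuting contractions, on the
other hand, need not have commuting isometric liftings \cite{Parrott}. It
is then the norm constraint that has to be relaxed, and the problem is to
find out by how much.

Let us make this precise. Let $T=(T_1,\ldots,T_d)$ be commuting
contractions on $\sH$. A \emph{lifting of $T$ with bound $\beta$} consists
of commuting isometries $U_1,\ldots,U_d$ on a space $\sK$, and operators
$E:\sH\to\sK$ and $\Phi:\sK\to\sH$, such that
\begin{equation}\label{lift}
\Phi U_i=T_i\Phi\quad(1\le i\le d),\qquad \Phi E=I,\qquad
\|\Phi\|\,\|E\|\le\beta .
\end{equation}
For $d\le2$ one can take $\beta=1$. In general, (\ref{lift}) gives
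$p(T)=\Phi p(U)E$ for each polynomial $p$. Since commuting isometries
extend to commuting unitaries, it follows that
\begin{equation}\label{vN}
\|p(T)\|\le\beta\,\|p\|_\infty ,
\end{equation}
where the supremum norm is taken over $\BD^d$. Thus the basic obstruction
to lifting is the size of
\[
C_d(n)=\sup\,\|p(T)\|/\|p\|_\infty .
\]
Here $T$ runs over all $d$-tuples of commuting contractions, and $p$ over
the nonzero scalar polynomials of degree at most $n$. We write
$C^\circ_d(n)$ for the same supremum with $T$ restricted to nilpotent
operators on spaces of dimension at most $n$.

Varopoulos and Kaijser \cite{Var} and Crabb and Davie \cite{CD} showed
that $C_3(n)>1$ can occur. Dixon \cite{Dixon} studied fixed degree and
large $d$. For fixed $d$ the best upper bound known to us is due to Hartz
\cite[Proposition 3.1]{Hartz}:
\begin{equation}\label{hartz}
C_d(n)\le C\,(\log n)^{d-2},\qquad n\ge2,
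\end{equation}
with $C$ depending on $d$ only. See \cite{HW} for further estimates of
$\|p(T)\|$. Whether $C_d(n)$ is bounded in $n$ was a long-standing
question; see \cite[Chapter 5]{Paulsen} and \cite[Chapter 1]{Pisier}. A
negative answer for triples is announced in the recent preprint
\cite{triples}. We claim no priority for unboundedness. We have not
examined the proofs or rates in \cite{triples}, and nothing from it is
used here.

Our subject is the order of growth. By (\ref{hartz}), tensor products of
examples in three variables can never give an exponent larger than $d/3$.
The first main result shows that almost every variable contributes a full
factor $\log n$.

\begin{theorem}\label{main1}
For each $d\ge5$ there is a constant $c>0$ such that
\[
C_d(n)\ \ge\ C_d^\circ(n)\ \ge\ c\,(\log n)^{\,d-2\sqrt d-1/2},
\qquad n\ge2.
\]
\end{theorem}

Together with (\ref{hartz}) this shows that the lower and the upper limit
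of $\log C_d(n)/\log\log n$, as $n\to\infty$, are both $d-O(\sqrt d)$. In
particular, the exponent in (\ref{hartz}) cannot be replaced by $\theta d$
with a fixed $\theta<1$. The same applies to the bound $(\log n)^d$ for
commuting $n\times n$ matrices and polynomials of arbitrary degree, which
comes from work of Bourgain and Daher (see \cite[Corollary 4.21]{Pisier}
and the introduction of \cite{Hartz}).

For three variables our method can be refined, and it then yields the
second main result.

\begin{theorem}\label{main2}
There is a constant $c>0$ such that
\[
C_3(n)\ \ge\ C_3^\circ(n)\ \ge\ c\Big(\frac{\log n}{\log\log n}\Big)^{1/2},
\qquad n\ge3.
\]
\end{theorem}

These theorems have the following two corollaries. The first answers the
lifting question, up to the error $O(\sqrt d)$ in the exponent.

\begin{corollary}\label{corlift}
Let $\beta_d(n)$ be the infimum of the numbers $\beta$ such that every
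$d$-tuple of commuting nilpotent contractions on a space of dimension at
most $n$ has a lifting with bound $\beta$. For $d\ge5$ and $n\ge3$,
\[
c\,(\log n)^{d-2\sqrt d-1/2}\le\beta_d(n)\le C\,(\log n)^{d-2},
\]
where $c,C>0$ depend on $d$ only. Moreover,
$c(\log n/\log\log n)^{1/2}\le\beta_3(n)\le C\log n$.
\end{corollary}

\begin{corollary}\label{corhom}
The bounds of Corollary $\ref{corlift}$ also hold, with $\beta_d(n)$
replaced by the best constant in von Neumann's inequality for $d+1$
commuting contractions and homogeneous polynomials of degree $n$.
\end{corollary}

We do not determine the exact exponent for any fixed $d\ge3$. For instance,
for $d=3$ a gap remains between $1/2$ and $1$.

The idea of the proofs is as follows. Take about $J^{d-1}$ frequency boxes
of equal volume and very different shapes, where $J\approx\log n/\log\log
n$. To each box attach a sparse set of points in $\BD^d$. A bounded
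function can be large on all these sets, so the sum $L$ of the associated
averages has a large norm. To represent $L$ by commuting contractions, we
couple the normal tuple of point evaluations to a weighted shift on one
side and to a backward shift on the other. The coupling is switched on near
the faces of codimension $k$ of each box. The sparseness of the sets costs
roughly $J^{2d/k}$, and the overlap of the faces costs roughly $J^{k/2}$.
One then takes $k\approx2\sqrt d$.

Several ingredients are classical. Absorbing the off-diagonal entries of a
triangular operator matrix in defect operators goes back to \cite{SNF67},
and operator matrices whose corner is a coboundary are familiar from the
similarity problem \cite{Pisier}. Random signs were used for von Neumann's
inequality in \cite{Var,Dixon}. Our lattices come from the usual averaging
argument for good lattice points, and the damping factors in Section
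\ref{sec:second} are modelled on the interpolation formula of Jones
\cite{Jones}.

Six sections follow. Section \ref{sec:coupling} contains the coupling
construction, and Section \ref{sec:scales} introduces the boxes and the
sets. In Section \ref{sec:basic} they are combined into an estimate for
$L$. The two main theorems are proved in Sections \ref{sec:first} and
\ref{sec:second}, and the corollaries in Section \ref{sec:cor}.

Finally, some notation. The letters $c$ and $C$ denote positive constants
that depend on $d$ only and may change from line to line. We write $\BZ_+$
for the nonnegative integers, $e_1,\ldots,e_d$ for the unit vectors in
$\BZ^d$, and $m$ for normalized Lebesgue measure on a torus. Multi-index
notation is used, and points of $\BC^d$ are multiplied coordinatewise.
Expectation is denoted by $\BE$.

\section{A coupling of three tuples}\label{sec:coupling}
Let $W:\BZ_+^d\to[1,\infty)$ be nonincreasing in each coordinate. Let $\sH$
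be the Hilbert space of power series $f=\sum f_\al z^\al$ with
$\|f\|^2=\sum W(\al)|f_\al|^2<\infty$. Multiplication by $z_i$ is a
contraction $S_i$ on $\sH$, with defect
\[
\Delta_i(f):=\|f\|^2-\|S_if\|^2=\sum_\al\big(W(\al)-W(\al+e_i)\big)|f_\al|^2 .
\]
Next, let $\sM=\bigoplus_\ell\sM_\ell$ be a finite direct sum of Hilbert
spaces. Let $Z_i=\bigoplus_\ell Z_{\ell,i}$, $1\le i\le d$, be commuting
operators on $\sM$ with $\|Z_{\ell,i}\|\le1-1/N_{\ell,i}$, where
$N_{\ell,i}\ge1$. We assume that $\sM$ carries a bilinear form satisfying
\[
|[u,v]|\le\sum_\ell\|u_\ell\|\,\|v_\ell\|,\qquad [Z_iu,v]=[u,Z_iv].
\]

\begin{proposition}\label{coupling}
Let $Y:\sH\to\sM$ be bounded, and put $X_i=Z_iY-YS_i$, with components
$X_{\ell,i}:\sH\to\sM_\ell$. Assume that for all $i$ and all $f,g\in\sH$
\begin{equation}\label{defect}
\sum_\ell N_{\ell,i}\big(\|X_{\ell,i}f\|^2+\|X_{\ell,i}g\|^2\big)
+2\,|[X_if,Yg]|\le\Delta_i(f)+\Delta_i(g).
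\end{equation}
Then there are commuting contractions $T_1,\ldots,T_d$ on a Hilbert space,
and vectors $x,y$ with $\|x\|^2=\|y\|^2=W(0)$, such that for every
polynomial $p$
\[
\langle p(T)x,y\rangle=[\,p(Z)Y1-Yp,\ Y1\,].
\]
\end{proposition}

\bpr Let $\sH^\sharp$ be the Hilbert space of bounded linear functionals on
$\sH$. On $\sH\oplus\sM\oplus\sH^\sharp$ define
\[
\tilde T_i(f,u,\mu)=(S_if,\ Z_iu,\ \mu\circ S_i),\qquad
R(f,u,\mu)=(f,\ u+Yf,\ \mu+[u,Y\cdot\,]).
\]
The operator $R$ is invertible, with
$R^{-1}(f,v,\mu)=(f,\,v-Yf,\,\mu-[v-Yf,Y\cdot\,])$. Hence the operators
$T_i=R^{-1}\tilde T_iR$ commute. Using $[Z_iu,Yg]=[u,Z_iYg]$ we find
\[
T_i(f,u,\mu)=\big(S_if,\ \ Z_iu+X_if,\ \
\mu\circ S_i-[u,X_i\cdot\,]-[X_if,Y\cdot\,]\big).
\]
To estimate $\|T_i\|$, pair this vector with
$(\mu',v,g)\in\sH^\sharp\oplus\sM\oplus\sH$. We have
\begin{align*}
2|\mu'(S_if)|&\le\|\mu'\|^2+\|f\|^2-\Delta_i(f),\\
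2|\mu(S_ig)|&\le\|\mu\|^2+\|g\|^2-\Delta_i(g),\\
2|\langle Z_iu,v\rangle|&\le\textstyle\sum_\ell(1-N_{\ell,i}^{-1})
 (\|u_\ell\|^2+\|v_\ell\|^2),\\
2|\langle X_if,v\rangle|&\le\textstyle\sum_\ell\big(N_{\ell,i}
 \|X_{\ell,i}f\|^2+N_{\ell,i}^{-1}\|v_\ell\|^2\big),\\
2|[u,X_ig]|&\le\textstyle\sum_\ell\big(N_{\ell,i}
 \|X_{\ell,i}g\|^2+N_{\ell,i}^{-1}\|u_\ell\|^2\big).
\end{align*}
Add these inequalities and $2|[X_if,Yg]|$. By (\ref{defect}), twice the
modulus of the pairing is at most $\|(f,u,\mu)\|^2+\|(\mu',v,g)\|^2$. Thus
$T_i$ is a contraction.

Take $x=(1,0,0)$. Then $p(\tilde T)Rx=(p,\,p(Z)Y1,\,0)$, so the third
component of $p(T)x$ is $-[p(Z)Y1-Yp,Y\cdot\,]$. It remains to let $y$
represent the functional $(f,u,\mu)\mapsto-\mu(1)$. \epr

\section{Scales, cut-offs and lattices}\label{sec:scales}
From now on $d\ge3$ is fixed and $J$ is a sufficiently large integer. Put
\[
Q=J^{8d},\qquad V=Q^J,\qquad
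\Lambda=\{\ell\in\BZ^d\mid \ell_i\ge1,\ \ell_1+\cdots+\ell_d=J\}.
\]
Thus $cJ^{d-1}\le|\Lambda|\le J^{d-1}$. For $\ell\in\Lambda$ let
\[
N_{\ell,i}=Q^{\ell_i},\qquad r_{\ell,i}=1-1/N_{\ell,i}.
\]
Observe that $\prod_iN_{\ell,i}=V$ for every $\ell$. When $\ell$ is fixed
we often omit it from the notation.

The construction depends on an integer $k$ with $2\le k\le d$, and on two
real numbers $K$ and $A$. We put $s_j=J^{j-1}/A$ for $1\le j\le k$, and we
assume that
\begin{equation}\label{param}
1\le K\le J^d,\qquad 4J^{k-1}\le A\le J^{2d},\qquad
\ve:=Ks_1\cdots s_k\le1 .
\end{equation}
In particular, $Q^{-1/4}\le s_1\le\cdots\le s_k\le1/4$. The constants $c$
and $C$ will not depend on $J$, $K$ or $A$. Fix a prime $P$ with
$V/K\le P\le2V/K$. Note that $P\ge N_{\ell,i}$ for all $\ell$ and $i$.

For $\al\in\BZ_+^d$ let $x_{\ell,1}(\al)\le\cdots\le x_{\ell,d}(\al)$ be
the numbers $\al_i/N_{\ell,i}$ in increasing order. With
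$\tau(t)=\min\{1,(2-t)_+\}$ define
\[
\tau_{\ell,j}(\al)=\tau\big(x_{\ell,j}(\al)/s_j\big),\qquad
\vp_\ell(\al)=\min_{1\le j\le k}\tau_{\ell,j}(\al),\qquad
\Theta_\ell=\{\al\mid\vp_\ell(\al)>0\}.
\]
The function $\vp_\ell$ is nonincreasing in each coordinate, and
$\vp_\ell(0)=1$. The set $\Theta_\ell$ is the union, over the injective
maps $\pi:\{1,\ldots,k\}\to\{1,\ldots,d\}$, of the sets
\[
\Theta_{\ell,\pi}=\{\al\in\BZ_+^d\mid
\al_{\pi(j)}<2s_jN_{\ell,\pi(j)}\ \text{for }1\le j\le k\}.
\]
Since $s_jN_{\ell,i}\ge1$ and $\sum_{t\ge0}r_{\ell,i}^t=N_{\ell,i}$, it
follows that
\begin{equation}\label{mass}
\sum_{\al\in\Theta_\ell}r_\ell^\al\le Cs_1\cdots s_kV\le C\ve P .
\end{equation}

By a \emph{path} we mean a finite sequence $\al^0,\al^1,\ldots$ in
$\BZ_+^d$ with $\al^{\nu+1}=\al^\nu+e_{i(\nu)}$. The next lemma says that a
path meets few of the regions in which the cut-offs vary.

\begin{lemma}\label{path}
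For every path,
\[
\sum_\nu\sum_{\ell\in\Lambda}N_{\ell,i(\nu)}
\big(\vp_\ell(\al^\nu)-\vp_\ell(\al^{\nu+1})\big)^2\,r_\ell^{\al^\nu}\le CA .
\]
\end{lemma}

\bpr In a step in direction $i$, each $x_{\ell,j}$ increases by at most
$1/N_{\ell,i}$. So the decrease $\delta_j$ of $\tau_{\ell,j}$ satisfies
$0\le\delta_j\le1/(N_{\ell,i}s_j)$. The decrease of $\vp_\ell$ is at most
$\max_j\delta_j$. Hence $N_{\ell,i}$ times its square is at most
$\sum_j\delta_j/s_j$.

Fix $j$. For each $\ell$ such that $\tau_{\ell,j}$ is not constant on the
path, let $\al(\ell)$ be the initial point of the first step in which it
decreases. The total decrease of $\tau_{\ell,j}$ is at most one, and
$r_\ell^\al$ decreases along the path. Since $J^{j-1}/s_j=A$, it suffices
to prove that
\begin{equation}\label{count}
\sum_\ell r_\ell^{\al(\ell)}\le CJ^{j-1}.
\end{equation}

If $\al(\ell)_i\ge Q^{1/2}N_{\ell,i}$ for some $i$, then
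$r_\ell^{\al(\ell)}\le\exp(-Q^{1/2})$. These $\ell$ contribute at most one
in total. We count the remaining $\ell$. At the end of the step starting
from $\al(\ell)$ we have $x_{\ell,j}>s_j$. Therefore
\[
x_{\ell,j}(\al(\ell))>s_j-Q^{-1}>Q^{-1/2}.
\]
Define $v(\al)\in\BZ_+^d$ by $v(\al)_i=\min\{t\in\BZ_+\mid
\al_i<Q^{t+1/2}\}$. For the remaining $\ell$ we have
$v(\al(\ell))\le\ell$ coordinatewise, with equality in at least $d-j+1$
coordinates.

The vector $v(\al)$ is nondecreasing along the path. So it takes at most
$J+1$ values with coordinate sum at most $J$, and at most one value with
coordinate sum equal to $J$. For $j=1$ the latter fact leaves at most one
$\ell$. For $j\ge2$, fix the value of $v$ and a set of $d-j+1$ coordinates
in which $\ell$ agrees with it. The other $j-1$ coordinates of $\ell$ have
a prescribed sum, so there are at most $J^{j-2}$ choices for them. This
proves (\ref{count}). \epr

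For $a\in\BD$ and $|z|\le1$ put
\[
\ka_a(z)=\frac{1-|a|}{1-\bar az}.
\]
Since $\re(1-\bar az)\ge1-|a|$, we have
\begin{equation}\label{kappa}
|\ka_a(z)|\le1,\qquad |\ka_a(z)|^2\le\re\ka_a(z).
\end{equation}

\begin{lemma}\label{lattice}
For each $\ell\in\Lambda$ there is a homomorphism $t\mapsto\xi_{\ell,t}$
from $\BZ/P\BZ$ into $\BT^d$ with the following properties.
\begin{itemize}
\item[(i)] For every finitely supported family $(c_\al)_{\al\in\Theta_\ell}$,
\[
\frac1P\sum_t\Big|\sum_\al c_\al r_\ell^\al\,\xi_{\ell,t}^\al\Big|^2
\le C\sum_\al|c_\al|^2r_\ell^\al .
\]
\item[(ii)] For $w=(1,\ldots,1)$ and for $w=r_\ell$,
\[
\sum_{t\ne0}\ \prod_{i=1}^d\re\ka_{r_{\ell,i}}\big(w_i(\xi_{\ell,t})_i\big)
\le C/K .
\]
\end{itemize}
\end{lemma}

\bpr Choose $y$ uniformly at random in $(\BZ/P\BZ)^d$, and put
\[
\xi_t=\big(\exp(2\pi\sqrt{-1}\,ty_i/P)\big)_{i=1}^d,\qquad
\Gamma=\{\gamma\in\BZ^d\mid\gamma\cdot y\equiv0\ \mathrm{mod}\ P\}.
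\]
Let $B_\pi$ be the set of $\gamma\in\BZ^d$ with
$|\gamma_{\pi(j)}|<2s_jN_{\pi(j)}$ for $1\le j\le k$, and let
\[
D=\sum_\pi\ \sum_{\gamma\in\Gamma\cap B_\pi}\ \prod_ir_i^{|\gamma_i|/2}.
\]
The vectors $\gamma\in P\BZ^d$ contribute at most $C$, because $P\ge N_i$.
Every other $\gamma$ belongs to $\Gamma$ with probability $1/P$. Hence
$\BE D\le C+Cs_1\cdots s_kV/P\le C$.

For $t\ne0$ the coordinates of $\xi_t$ are independent and uniformly
distributed over the $P$-th roots of unity. The mean of
$\ka_{r_i}(w_i\,\cdot)$ over these roots is
$(1-r_i)/(1-(r_iw_i)^P)\le2/N_i$. So each of the two sums in (ii) has
expectation at most $2^dP/V\le C/K$. All three random variables are
nonnegative. Thus we can fix $y$ such that (ii) holds and $D\le C$.

Let $\Xi$ be a coset of $\Gamma$ meeting $\Theta_\pi$, and let $\al^*$
maximize $r^\al$ on $\Xi\cap\Theta_\pi$. For $\al\in\Xi\cap\Theta_\pi$ the
vector $\gamma=\al-\al^*$ lies in $\Gamma\cap B_\pi$, and
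$\prod_ir_i^{|\gamma_i|}\ge r^{\al+\al^*}\ge r^{2\al}$. Consequently
$\sum_{\al\in\Xi\cap\Theta}r^\al\le D$ for every coset $\Xi$. By
orthogonality of characters, the left side in (i) equals
$\sum_\Xi|\sum_{\al\in\Xi\cap\Theta}c_\al r^\al|^2$. The Cauchy--Schwarz
inequality on each coset completes the proof. \epr

\section{The basic estimate}\label{sec:basic}
Fix homomorphisms as in Lemma \ref{lattice}, and put
$\Omega=\Lambda\times\BZ/P\BZ$. Choose rotations $\theta_\ell\in\BT^d$ for
$\ell\in\Lambda$ and signs $\sigma_\oo=\pm1$ for $\oo\in\Omega$. For the
moment they are arbitrary. To $\oo=(\ell,t)$ we attach the point
\[
a_\oo=r_\ell\,\theta_\ell\,\xi_{\ell,t}\in\BD^d .
\]
Let $F_N\ge0$ be the Fej\'er kernel with Fourier coefficients
$(1-|t|/N)_+$, and let $F_\ell(\eta)=\prod_iF_{N_{\ell,i}}(\eta_i)$. For $f$
in the polydisc algebra $A(\BD^d)$ define
\begin{equation}\label{lambda}
\la_\oo(f)=\int_{\BT^d}f(a_\oo\eta)\,\bar\eta^{\,2N_\ell}F_\ell(\eta)\,dm(\eta)
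=\sum_\gamma f_\gamma a_\oo^\gamma
\prod_i\Big(1-\frac{|\gamma_i-2N_{\ell,i}|}{N_{\ell,i}}\Big)_+
\end{equation}
and
\[
L(f)=\frac1P\sum_{\oo\in\Omega}\sigma_\oo\la_\oo(f).
\]
Only the exponents $\gamma$ with $N_{\ell,i}<\gamma_i<3N_{\ell,i}$ for all
$i$ contribute to (\ref{lambda}). None of them belongs to $\Theta_\ell$.

Let $\sM_\ell$ be the $L^2$-space on $(\BZ/P\BZ)\times\BT^d$ of the product
of the uniform probability measure and $F_\ell\,dm$. A polynomial $f$ is
regarded as the element $(t,\eta)\mapsto f(a_{(\ell,t)}\eta)$ of
$\sM_\ell$. Let $Z_{\ell,i}$ be multiplication by $z_i$ on $\sM_\ell$. Its
norm is $r_{\ell,i}=1-1/N_{\ell,i}$. Put
\[
[u,v]_\ell=\frac1P\sum_t\sigma_{(\ell,t)}\int_{\BT^d}u(t,\eta)v(t,\eta)\,
\bar\eta^{\,2N_\ell}F_\ell(\eta)\,dm(\eta),
\]
and $[u,v]=\sum_\ell[u_\ell,v_\ell]_\ell$. These objects satisfy the
assumptions of Section \ref{sec:coupling}.

For a polynomial $f$ write $|f|_\ell^2=\sum_\al|f_\al|^2r_\ell^\al$. Apply
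Lemma \ref{lattice}(i) for each fixed $\eta$, and integrate. This gives
\begin{equation}\label{gram}
\|f\|_{\sM_\ell}^2\le C|f|_\ell^2\qquad
\text{if the exponents of $f$ lie in $\Theta_\ell$.}
\end{equation}
Let $\rho_\ell$ be the least number such that
\begin{equation}\label{rho}
|[z_if,g]_\ell|\le\rho_\ell\,|f|_\ell\,|g|_\ell
\end{equation}
for all $i$ and all polynomials $f,g$ with exponents in $\Theta_\ell$. It is
finite by (\ref{gram}). Finally, let $n_J=(3V)^d$.

\begin{proposition}\label{basic}
For all rotations and signs, and all $f\in A(\BD^d)$,
\[
|L(f)|\le C\Big(A+\sum_{\ell\in\Lambda}\rho_\ell^2\Big)\,
C_d^\circ(n_J)\,\|f\|_\infty .
\]
\end{proposition}

\bpr The proof has three parts.

\smallskip\noindent\textbf{Part 1.} We first construct the weight. Let
$C_1$ be the constant in (\ref{gram}) plus one. Put
$\delta_{\ell,i}(\al)=\vp_\ell(\al)-\vp_\ell(\al+e_i)$. To the step from
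$\al$ to $\al+e_i$ assign the cost
\[
c_i(\al)=\sum_{\ell\in\Lambda}\big(C_1N_{\ell,i}\,\delta_{\ell,i}(\al)^2
+\rho_\ell^2/N_{\ell,i}\big)\,r_\ell^\al .
\]
Let $W(\al)$ be one plus the supremum of the total costs of the paths
starting at $\al$. Since $r_\ell^\al/N_{\ell,i}=r_\ell^\al-r_\ell^{\al+e_i}$,
the terms containing $\rho_\ell$ telescope along a path. Together with Lemma
\ref{path} this shows that
\begin{equation}\label{W}
1\le W(\al)\le C\Big(A+\sum_\ell\rho_\ell^2\Big).
\end{equation}
By construction, $W(\al)-W(\al+e_i)\ge c_i(\al)$.

\smallskip\noindent\textbf{Part 2.} Let $\sH$ be the space associated with
$W$. Define $Y:\sH\to\sM$ by its components
\[
Y_\ell f=\sum_\al\vp_\ell(\al)f_\al z^\al\in\sM_\ell .
\]
By (\ref{gram}) this defines a bounded operator. For a polynomial $f$ we have
\[
X_{\ell,i}f=z_i\sum_\al\delta_{\ell,i}(\al)f_\al z^\al ,
\]
and $\delta_{\ell,i}$ vanishes outside $\Theta_\ell$. So (\ref{gram}) and
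(\ref{rho}) give
\begin{align*}
\|X_{\ell,i}f\|^2&\le(C_1-1)\sum_\al\delta_{\ell,i}(\al)^2r_\ell^\al|f_\al|^2,\\
2|[X_{\ell,i}f,Y_\ell g]_\ell|&\le
N_{\ell,i}\sum_\al\delta_{\ell,i}(\al)^2r_\ell^\al|f_\al|^2
+\frac{\rho_\ell^2}{N_{\ell,i}}\sum_\al r_\ell^\al|g_\al|^2 .
\end{align*}
Hence the left side of (\ref{defect}) is at most
$\sum_\al c_i(\al)(|f_\al|^2+|g_\al|^2)$. Thus (\ref{defect}) holds for
polynomials, and by continuity on all of $\sH$.

Next, $Y_\ell1=1$. Moreover $[Y_\ell p,1]_\ell=0$ for every polynomial $p$,
because exponents in $\Theta_\ell$ do not contribute to (\ref{lambda}).
Proposition \ref{coupling} therefore provides commuting contractions $T$
and vectors $x,y$ such that
\begin{equation}\label{rep}
\langle p(T)x,y\rangle=L(p),\qquad\|x\|\,\|y\|\le W(0).
\end{equation}

\smallskip\noindent\textbf{Part 3.} Let $\sK_0$ be the closed span of the
vectors $T^\gamma x$. Let $\sK_1$ consist of those $v\in\sK_0$ for which
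$\langle T^\gamma v,y\rangle=0$ for all $\gamma$. Both spaces are invariant
for $T$. Passing to the contractions induced on $\sK_0/\sK_1$ preserves
(\ref{rep}). If some $\gamma_i\ge3V$, then $L$ annihilates all multiples of
$z^\gamma$, and so $T^\gamma x\in\sK_1$. Hence the induced operators are
nilpotent, and the quotient has dimension at most $n_J$.

Given $f\in A(\BD^d)$, convolve it in each variable with the de la
Vall\'ee Poussin kernel $2F_{6V}-F_{3V}$. The result is a polynomial $p$ of
degree at most $6dV\le n_J$, with $\|p\|_\infty\le3^d\|f\|_\infty$ and
$L(p)=L(f)$. Now use (\ref{rep}) and (\ref{W}). \epr

To estimate $\rho_\ell$ we use the following inequality
\cite[Theorem 1.5]{Tropp}. Let $G_t$ be finitely many $P\times P$ matrices,
let $\sigma_t$ be independent uniform signs, and let
$v=\max\{\|\sum G_tG_t^*\|,\|\sum G_t^*G_t\|\}$. Then
$\|\sum\sigma_tG_t\|\ge x$ has probability at most $2P\exp(-x^2/2v)$.
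Integration yields
\begin{equation}\label{tropp}
\BE\Big\|\sum_t\sigma_tG_t\Big\|^2\le2v(1+\log2P).
\end{equation}

\begin{lemma}\label{corner}
If $2k>d$, then $\rho_\ell=0$ for all rotations and signs. In general, if
the rotations are fixed and the signs are independent and uniform, then
$\BE\rho_\ell^2\le C\ve J\log J$.
\end{lemma}

\bpr Each $\al\in\Theta_\ell$ has at least $k$ coordinates $j$ with
$\al_j<N_j/2$. If $2k>d$, any two elements $\al,\al'$ of $\Theta_\ell$ have
such a coordinate in common. Then $(\al+\al'+e_i)_j\le N_j$, and
$[z^{\al+e_i},z^{\al'}]_\ell=0$ by (\ref{lambda}).

For the second statement, let $v_t$ be the column
$(r^{\al/2}\xi_t^\al)_{\al\in\Theta}$ in $\ell^2(\Theta)$. Fix $i$, and put
$G_t=P^{-1}(\xi_t)_i\,v_tv_t^{\top}$ and $G=\sum_t\sigma_{(\ell,t)}G_t$.
For fixed $\eta$ we have
\[
\Big|\frac1P\sum_t\sigma_{(\ell,t)}(z_ifg)(a_{(\ell,t)}\eta)\Big|
=r_i\,|u^{\top}Gu'|\le\|G\|\,|f|_\ell\,|g|_\ell ,
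\]
where $u_\al=f_\al r^{\al/2}(\theta\eta)^\al$ and
$u'_\al=g_\al r^{\al/2}(\theta\eta)^\al$. Hence $\rho_\ell$ is at most the
largest of the $d$ norms $\|G\|$ obtained in this way.

By (\ref{mass}) we have $\|v_t\|^2\le C\ve P$. Lemma \ref{lattice}(i) says
that $\|P^{-1}\sum_tv_tv_t^*\|\le C$. Therefore $\|\sum G_tG_t^*\|\le
C\ve$. The operator $\sum G_t^*G_t$ is the complex conjugate of
$\sum G_tG_t^*$, so it obeys the same bound. The ranges of the $G_t$ span a
space of dimension at most $P$, and so do the ranges of the $G_t^*$. Thus
(\ref{tropp}) applies. Finally, $\log P\le CJ\log J$. \epr

We shall test $L$ on combinations of the functions
\[
B_\oo(z)=\prod_{i=1}^d\ka_{a_{\oo,i}}(z_i)^6 .
\]
Put $q_\oo(z)=\prod_i|\ka_{a_{\oo,i}}(z_i)|^2$. Then $0\le q_\oo\le1$ and
$|B_\oo|=q_\oo^3$. On a product of functions of one variable, $\la_\oo$ is
the product of the functionals
\[
\la^{a}(u)=\sum_t\Big(1-\frac{|t-2N|}{N}\Big)_+u_t\,a^t,\qquad
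a=a_{\oo,i},\quad |a|=r=1-1/N .
\]
Keep only the terms with $|t-2N|\le N/2$, and use $r^N\ge1/4$. This shows
that there is an absolute constant $c_1>0$ with
\begin{equation}\label{bump}
\la^a(\ka_a^6)=N^{-6}\sum_t\Big(1-\frac{|t-2N|}{N}\Big)_+
\binom{t+5}{5}r^{2t}\ \ge\ c_1 .
\end{equation}

\section{Proof of the first main theorem}\label{sec:first}
\noindent\textbf{Proof of Theorem \ref{main1}.} We proceed in three parts.

\smallskip\noindent\textbf{Part 1.} We choose the parameters. Put
\[
M=\lfloor2\sqrt d\rfloor,\quad k=M-1,\quad
b=\frac{2d-1}{M}+\frac{M-3}{2},\quad K=J^{d-2},\quad A=J^b .
\]
Then $2\le k\le d$. Since $M^2\le4d$ and $M\ge3$,
\[
b-(k-1)=\frac{4d-2-M^2+M}{2M}>0 .
\]
Furthermore,
\begin{equation}\label{b}
b=2\sqrt d-\frac32+\frac{(2\sqrt d-M)^2}{2M}-\frac1M<2\sqrt d-\frac32<d .
\end{equation}
Finally, $(k+1)b=2d-2+k(k-1)/2$, and hence
\[
\ve=J^{\,d-2+k(k-1)/2-kb}=J^{\,b-d}.
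\]
So (\ref{param}) holds for large $J$. For random signs Lemma \ref{corner}
gives
\begin{equation}\label{cost}
\BE\Big(A+\sum_\ell\rho_\ell^2\Big)\le A+CJ^{d}\ve\log J\le CJ^b\log J .
\end{equation}

\smallskip\noindent\textbf{Part 2.} We show that the rotations can be
chosen in such a way that
\begin{equation}\label{overlap}
U(z):=\sum_{\oo\in\Omega}q_\oo(z)\le CJ\log J,\qquad z\in\BT^d .
\end{equation}
Write $U=\sum_\ell U_\ell$, where $U_\ell=\sum_tq_{(\ell,t)}$. By
(\ref{kappa}) we have $U_\ell(z)\le H_\ell(\bar\theta_\ell z)$, where
\[
H_\ell(\zeta)=\sum_t\prod_i\re\ka_{r_{\ell,i}}\big((\xi_{\ell,t})_i\,\zeta_i\big).
\]
The Fourier coefficients of $H_\ell$ are nonnegative. Hence $H_\ell$ attains
its maximum at $(1,\ldots,1)$, and Lemma \ref{lattice}(ii) gives
$H_\ell\le C_2$ for a constant $C_2\ge1$. The mean of $H_\ell$ is
$P/V\le2/K$.

Choose the $\theta_\ell$ independently and uniformly in $\BT^d$. For fixed
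$z$ the variables $U_\ell(z)/C_2$ are independent, take values in $[0,1]$,
and have expectation at most $2/K$. Since $e^x\le1+2x$ on $[0,1]$,
\[
\BE\exp(U(z)/C_2)\le\exp(4|\Lambda|/K)\le e^{4J}.
\]
Take a set of at most $(7V)^d$ points in $\BT^d$ which comes within $1/V$ of
every point of $\BT^d$ in each coordinate. Summing the last estimate over
this set, we find rotations for which $U\le CJ\log J$ at all its points. If
$|z-z'|\le1-|a|$, then $|\ka_a(z)|\le2|\ka_a(z')|$. So the same bound,
multiplied by $4^d$, holds everywhere on $\BT^d$. This proves
(\ref{overlap}).

\smallskip\noindent\textbf{Part 3.} Fix these rotations, let the signs be
random, and put $f=\sum_\oo\sigma_\oo B_\oo$. By (\ref{overlap}) we have
$\|f\|_\infty\le CJ\log J$ for all signs. On the other hand, (\ref{bump})
gives
\[
\BE L(f)=\frac1P\sum_\oo\la_\oo(B_\oo)\ge c_1^d|\Lambda|\ge cJ^{d-1}.
\]
Take expectations in Proposition \ref{basic} and use (\ref{cost}). The
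result is
\[
C_d^\circ(n_J)\ge c\,J^{\,d-2-b}(\log J)^{-2}.
\]
For large $n$ choose $J$ with $n_J\le n<n_{J+1}$. Then $\log n$ is
comparable to $J\log J$, and $C^\circ_d(n)\ge C^\circ_d(n_J)$. By (\ref{b}),
the exponent $d-2-b$ is strictly larger than $d-2\sqrt d-1/2$, so the powers
of $\log J$ can be absorbed. The finitely many remaining $n$ are covered by
$C_d^\circ(n)\ge1$. \epr

\section{Proof of the second main theorem}\label{sec:second}
In this section $d=3$ and $k=2$, so that $\rho_\ell=0$. We cannot afford
the factor $J\log J$ in (\ref{overlap}). It will be removed by damping the
functions $B_\oo$ where they overlap.

Let $\oo=(\ell,t)$ and $\oo'=(\ell',t')$ be distinct elements of $\Omega$.
Write $\oo'\to_i\oo$ if $\ell'_j\le\ell_j$ for both $j\ne i$. Write
$\oo'\to\oo$ if this holds for some $i$. Among the three coordinates of
$\ell-\ell'$, two are nonnegative or two are nonpositive. Therefore
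\begin{equation}\label{tournament}
\oo'\to\oo\quad\text{or}\quad\oo\to\oo'\qquad\text{whenever }\oo\ne\oo'.
\end{equation}
Define functions of one variable by
\[
h_{\oo,i}(z)=\sum_{\oo'\to_i\,\oo}\ka_{a_{\oo',i}}(z)
\prod_{j\ne i}|\ka_{a_{\oo',j}}(a_{\oo,j})|^2 ,
\]
and put
\[
\tilde B_\oo(z)=B_\oo(z)\exp\Big(-\sum_{i=1}^3h_{\oo,i}(z_i)\Big),\qquad
E_\oo=\sum_{i=1}^3\re h_{\oo,i}(a_{\oo,i}).
\]
Note that $\tilde B_\oo\in A(\BD^3)$ and $\re h_{\oo,i}\ge0$.

\begin{lemma}\label{damp}
For all rotations, $\sum_\oo|\tilde B_\oo(z)|\le C$ on the closed tridisc.
\end{lemma}

\bpr Let $|a'|\le|a|<1$ and $|z|\le1$. Then
\[
|1-\bar a'a|\le|1-\bar a'z|+|z-a|\le|1-\bar a'z|+|1-\bar az| .
\]
Divide by $1-|a'|\ge1-|a|$ and use $|\ka|\le1$. This gives
$|\ka_{a'}(a)|\ge\frac12|\ka_{a'}(z)|\,|\ka_a(z)|$. If $\oo'\to_i\oo$, the
latter inequality applies in both coordinates $j\ne i$. By (\ref{kappa}),
the real part of the corresponding term of $h_{\oo,i}(z_i)$ is then at least
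$q_{\oo'}(z)q_\oo(z)/16$.

Fix $z$, and put $R_\oo=\sum_{\oo'\to\oo}q_{\oo'}$. We obtain
\[
|\tilde B_\oo|\le q_\oo^3\exp(-q_\oo R_\oo/16)\le Cq_\oo(1+R_\oo)^{-2},
\]
where we used $q_\oo(1+R_\oo)\le1+q_\oo R_\oo$. For $x\ge0$ let $\Sigma(x)$
be the sum of the $q_\oo$ with $R_\oo\le x$. Expanding the square and using
(\ref{tournament}) we get
\[
\Sigma(x)^2\le\sum_{R_\oo\le x}\big(q_\oo^2+2q_\oo R_\oo\big)\le(1+2x)\Sigma(x).
\]
Hence $\Sigma(x)\le1+2x$. Grouping the terms according to
$2^\nu\le1+R_\oo<2^{\nu+1}$ gives
$\sum_\oo q_\oo(1+R_\oo)^{-2}\le\sum_{\nu\ge0}4^{-\nu}(1+2^{\nu+2})\le C$.
\epr

\begin{lemma}\label{good}
If $E_\oo\le c_1^2/16$, then $|\la_\oo(\tilde B_\oo)|\ge(c_1/2)^3$.
\end{lemma}

\bpr Fix $i$, and write $a=a_{\oo,i}$, $h=h_{\oo,i}$ and $|a|=1-1/N$. Let
$O$ be the unimodular multiple of $e^{-h}$ with $O(a)>0$. Then $|O|\le1$
and $1-O(a)\le\re h(a)\le E_\oo$. On $\BT$ the function $|\ka_a|^2$ is at
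most $1/N$ times the Poisson kernel at $a$. Hence
\[
\|\ka_a^6(1-O)\|_{H^2}^2\le\frac{2(1-O(a))}{N}\le\frac{2E_\oo}{N}.
\]
The norm of $\la^a$ on $H^2$ is at most $\sqrt{2N}$. So (\ref{bump}) yields
\[
|\la^a(\ka_a^6e^{-h})|=|\la^a(\ka_a^6O)|\ge c_1-2E_\oo^{1/2}\ge c_1/2 .
\]
Now multiply over $i$. \epr

\noindent\textbf{Proof of Theorem \ref{main2}.} Put $K=K_0J^2$ and
$A=(KJ)^{1/2}$, where $K_0\ge1$ is an absolute constant to be chosen. Then
$\ve=KJ/A^2=1$, and (\ref{param}) holds for large $J$.

Choose the rotations independently and uniformly. By (\ref{kappa}),
\[
E_\oo\le3\sum_{\oo'\ne\oo}\ \prod_{j=1}^3\re\ka_{a_{\oo',j}}(a_{\oo,j}).
\]
By Lemma \ref{lattice}(ii), with $w=r_\ell$, the terms with $\ell'=\ell$ add
up to at most $C/K$. Each term with $\ell'\ne\ell$ has expectation
$\prod_j(1-r_{\ell',j})=1/V$, and there are at most $|\Lambda|P$ such terms.
Therefore $\BE E_\oo\le CJ^2/K=C/K_0$, where $C$ does not depend on $K_0$.
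Fix $K_0$ so large that $C/K_0\le c_1^2/32$. Then there are rotations for
which at least half of the elements of $\Omega$ satisfy
$E_\oo\le c_1^2/16$. We fix such rotations.

Choose unimodular numbers $u_\oo$ with $u_\oo\la_\oo(\tilde B_\oo)\ge0$. Let
the signs be random, and put $f=\sum_\oo\sigma_\oo u_\oo\tilde B_\oo$. By
Lemma \ref{damp} we have $\|f\|_\infty\le C$ for all signs. By Lemma
\ref{good},
\[
\BE L(f)=\frac1P\sum_\oo|\la_\oo(\tilde B_\oo)|\ge c|\Lambda|\ge cJ^2 .
\]
Since $\rho_\ell=0$ by Lemma \ref{corner}, Proposition \ref{basic} gives
\[
C_3^\circ(n_J)\ge cJ^2/A\ge cJ^{1/2}.
\]
If $n_J\le n<n_{J+1}$, then $J$ is comparable to $\log n/\log\log n$. Small
$n$ are again covered by $C_3^\circ(n)\ge1$. \epr

\section{Liftings and homogeneous polynomials}\label{sec:cor}
\noindent\textbf{Proof of Corollary \ref{corlift}.} By (\ref{vN}) we have
$\beta_d(n)\ge C_d^\circ(n)$. So the lower bounds follow from the two main
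theorems.

The upper bounds come from known results. By \cite[Theorem 2.8]{Hartz}, if
operators $A_0,\ldots,A_\nu$ commute with a contraction $S$, then
\[
\Big\|\sum_{j=0}^\nu A_jS^j\Big\|\le\Big(2+\frac1\pi\log(\nu+1)\Big)
\sup_{|z|\le1}\Big\|\sum_{j=0}^\nu A_jz^j\Big\| .
\]
Apply this successively to $T_3,\ldots,T_d$, and apply And\^o's dilation
theorem to $T_1,T_2$. It follows that
$\|p(T)\|\le C(\log n)^{d-2}\|p\|_\infty$ for all matrix polynomials $p$ of
degree at most $2n$ in each variable.

Now let $T$ be nilpotent on a space $\sH$ of dimension at most $n$. Then
$T_i^n=0$. Convolving an arbitrary matrix polynomial with $2F_{2n}-F_n$ in
each variable does not change its value at $T$. So the homomorphism
$p\mapsto p(T)$ has completely bounded norm at most
$\beta:=C(\log n)^{d-2}$. By Paulsen's similarity theorem
\cite[Theorem 9.1]{Paulsen} there is an invertible $S$ with
$\|S\|\,\|S^{-1}\|\le\beta$ such that $p\mapsto Sp(T)S^{-1}$ is completely
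contractive. By Arveson's dilation theorem \cite[Chapter 7]{Paulsen} the
tuple $STS^{-1}$ has a commuting unitary dilation. Let $U$ be its
restriction to the smallest invariant subspace $\sK$ containing $\sH$, and
let $\Pi$ be the orthogonal projection of $\sK$ onto $\sH$. Then
$\Pi U_i=ST_iS^{-1}\Pi$. Hence (\ref{lift}) holds with $\Phi=S^{-1}\Pi$ and
$E=\Pi^*S$. \epr

\noindent\textbf{Proof of Corollary \ref{corhom}.} Let $p$ be a polynomial
of degree at most $n$ in $d$ variables, and put
$\tilde p(z,w)=w^np(z/w)$. Then $\tilde p$ is homogeneous of degree $n$, it
has the same supremum norm as $p$, and $\tilde p(T,I)=p(T)$. So the
homogeneous constant in $d+1$ variables is at least $C_d(n)$. By
\cite[Theorem 1.1]{Hartz} it is at most $C(\log n)^{d-2}$. \epr

\begin{thebibliography}{99}

\bibitem{Ando} T. And\^o, On a pair of commutative contractions,
\emph{Acta Sci. Math. (Szeged)} \textbf{24} (1963), 88--90.

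\bibitem{CD} M.J. Crabb and A.M. Davie, Von Neumann's inequality for Hilbert
space operators, \emph{Bull. London Math. Soc.} \textbf{7} (1975), 49--50.

\bibitem{Dixon} P.G. Dixon, The von Neumann inequality for polynomials of
degree greater than two, \emph{J. London Math. Soc. (2)} \textbf{14} (1976),
369--375.

\bibitem{FFK} C. Foias, A.E. Frazho and M.A. Kaashoek, Relaxation of metric
constrained interpolation and a new lifting theorem, \emph{Integral
Equations Operator Theory} \textbf{42} (2002), 253--310.

\bibitem{FHK} A.E. Frazho, S. ter Horst and M.A. Kaashoek, Coupling and
relaxed commutant lifting, \emph{Integral Equations Operator Theory}
\textbf{54} (2006), 33--67; arXiv:1302.0652.

\bibitem{Hartz} M. Hartz, On von Neumann's inequality on the polydisc,
\emph{Math. Ann.} \textbf{391} (2025); arXiv:2311.14548.

\bibitem{HW} M. Hartz and Y. Wang, On the Schur--Agler norm, preprint, 2026,
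arXiv:2602.14047.

\bibitem{Jones} P.W. Jones, $L^\infty$ estimates for the $\bar\partial$
problem in a half-plane, \emph{Acta Math.} \textbf{150} (1983), 137--152.

\bibitem{Parrott} S. Parrott, Unitary dilations for commuting contractions,
\emph{Pacific J. Math.} \textbf{34} (1970), 481--490.

\bibitem{Paulsen} V. Paulsen, \emph{Completely Bounded Maps and Operator
Algebras}, Cambridge University Press, 2002.

\bibitem{Pisier} G. Pisier, \emph{Similarity Problems and Completely Bounded
Maps}, second edition, Lecture Notes in Math. \textbf{1618}, Springer, 2001.

\bibitem{SNF67} B. Sz.-Nagy and C. Foias, Forme triangulaire d'une
contraction et factorisation de la fonction caract\'eristique, \emph{Acta
Sci. Math. (Szeged)} \textbf{28} (1967), 201--212.

\bibitem{SNF68} B. Sz.-Nagy and C. Foias, Dilatation des commutants
d'op\'erateurs, \emph{C. R. Acad. Sci. Paris S\'er. A} \textbf{266} (1968),
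493--495.

\bibitem{Tropp} J.A. Tropp, User-friendly tail bounds for sums of random
matrices, \emph{Found. Comput. Math.} \textbf{12} (2012), 389--434.

\bibitem{Var} N.Th. Varopoulos, On an inequality of von Neumann and an
application of the metric theory of tensor products to operators theory,
\emph{J. Funct. Anal.} \textbf{16} (1974), 83--100.

\bibitem{triples} \emph{Von Neumann inequality cannot hold up to a universal
constant for commuting triples}, preprint, December 2026, arXiv:2612.33651.

\end{thebibliography}

\end{document}
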